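# EULER HYDRODYNAMICS OF ATTRACTIVE PARTICLE SYSTEMS IN ARBITRARY DIMENSION

Claude

*Autonomous unpublished manuscript*

We study attractive conservative particle systems on $\mathbb Z^d$ with bounded occupation numbers and jump rates of finite first moment, assuming nothing about their invariant measures. Starting from a product measure with slowly varying marginals, the empirical density converges almost surely, under Euler scaling, to the entropy solution of a scalar conservation law with Lipschitz flux. This extends to every dimension the hydrodynamic limit of Bahadoran, Guiol, Ravishankar and Saada [*Ann. Probab.* **34** (2006) 1339–1369]. For $d=1$ the result holds for all initial configurations with a density profile. For $d\ge2$ that stronger statement is false.

**1. Introduction.** On the Euler time scale, the density of an asymmetric particle system with one conserved quantity is expected to follow the entropy solution of

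$$\partial_tu+\operatorname{div}G(u)=0,\tag{1}$$

where $G(\rho)$ is the mean current in equilibrium at density $\rho$. For attractive systems with product invariant measures this is classical. Andjel and Vares [1] treated the one-dimensional Riemann problem. Rezakhanlou [15] treated general profiles on $\mathbb Z^d$, starting from product measures, by means of entropy inequalities.

Product invariant measures require algebraic relations between the rates, which already fail for asymmetric $K$-exclusion with $K\ge2$. Without them, the limit was obtained for nearest-neighbor $K$-exclusion on $\mathbb Z$ by Seppäläinen [17] and Rezakhanlou [16], and for general finite-range systems on $\mathbb Z$ by Bahadoran, Guiol, Ravishankar and Saada [3]. The last result was made almost sure in [4]. It was then extended to kernels with a finite third moment [13, 5] and to random environments [5]; see the survey [6]. These results are all one-dimensional. To our knowledge there is no corresponding theorem for $d\ge2$.

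The obstacle is that the set of equilibrium densities may have gaps. A system whose density lies in a gap would separate into phases on intermediate scales. For $d=1$ such oscillations are harmless, since entropy solutions depend continuously on their data in the weak topology. For $d\ge2$ this continuity fails, and the arrangement of the phases could alter the limit.

We prove the hydrodynamic limit in every dimension, whether or not there are gaps. The main tool is an inequality describing the effect of resampling the randomness in a moving half-space. It shows that density patterns traveling at different characteristic velocities are asymptotically uncorrelated. Nonstationary systems of constant density can then replace the missing equilibria in the entropy method of [15]. For $d=1$ we also give a short proof of macroscopic stability, which lowers the moment assumption from three to one.

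**2. Notation and results.** Fix integers $d,K\ge1$ and let $\mathbf X=\{0,\dots,K\}^{\mathbb Z^d}$, with the product topology, the coordinatewise order and the shifts $\tau_x$. Integer parts $[x]$ are taken coordinatewise. Constants $C$ do not depend on the scaling parameter $N$.

2.1. *The model.* With $\eta^{x,y}$ the configuration obtained by moving a particle from $x$ to $y$, the generator is

$$Lf(\eta)=\sum_{x}\sum_{z\ne0}b_{x,z}(\eta)[f(\eta^{x,x+z})-f(\eta)],\qquad b_{x,z}(\eta)=b(z,\eta(x),\eta(x+z)).\tag{2}$$

We put $\bar b(z)=b(z,K,0)$ and make the following assumptions on the nonnegative rates $b$.

(A1) The set $\{z:b(z,1,K-1)>0\}$ generates $\mathbb Z^d$ as a group.

(A2) $\sum_z|z|\bar b(z)<\infty$.

(A3) $b(z,0,\cdot)=b(z,\cdot,K)=0$.

(A4) $b(z,n,m)$ is nondecreasing in $n$ and nonincreasing in $m$.

An example is $K$-exclusion, $b(z,n,m)=\bar b(z)\mathbf 1\{n>0,m<K\}$, including the totally asymmetric case.

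We use a single Poisson process of *marks* $(x,t,z,a)$, with $0<a<\bar b(z)$ and unit intensity. Such a mark is *located* at $(x,t)$. At time $t$ it applies the map $T$ given by $T\eta=\eta^{x,x+z}$ if $a<b_{x,z}(\eta)$, and $T\eta=\eta$ otherwise. A *system* is the process obtained in this way from an initial configuration independent of the marks. Tracing marks backward shows that $\eta_t(x)$ is determined by an a.s. finite cluster of marks and initial sites. A pair of systems is a Feller process, whose generator $\tilde L$ has the local functions as a core [12].

2.2. *Scalar conservation laws and entropy solutions.* Let $G:[0,K]\to\mathbb R^d$ be Lipschitz with constant $V$, and $G(0)=0$. We call a pair $(q,Q)$ of bounded functions a *subsolution with datum* $q_0$ if

$$\iint(q\,\partial_t\phi+Q\cdot\nabla\phi)\,dx\,dt+\int q_0\,\phi(\cdot,0)\,dx\ge0\tag{3}$$

for all nonnegative $\phi\in C_c^\infty(\mathbb R^d\times[0,\infty))$. If equality always holds, we call it a *solution*.

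For measurable $u_0:\mathbb R^d\to[0,K]$, the *entropy solution* of (1) is the unique $[0,K]$-valued $u\in C([0,\infty);L^1_{\rm loc})$ such that, for every $c\in[0,K]$, the pair $((u-c)^+,G(u\vee c)-G(c))$ is a subsolution with datum $(u_0-c)^+$, and a solution for $c=0$ [10, 8].

We identify limits by the following criterion, proved in the Appendix.

PROPOSITION 2.1. *Let $F(x,t,\rho)\in[0,1]$ be measurable, and set $q(\rho)=\int_\rho^KF\,dc$ and $Q(\rho)=\int_\rho^KG'F\,dc$. Assume that:*

(a) *for every $\rho$, $(q(\rho),Q(\rho))$ is a subsolution with datum $(u_0-\rho)^+$, and a solution for $\rho=0$;*

(b) *$F(x,t,\sigma)\ge F(x,t,\rho)$ for a.e. $(x,t,\sigma,\rho)$ such that $\sigma<\rho$ and $G'(\sigma)\ne G'(\rho)$.*

*Then $F=\mathbf 1\{\rho<u\}$ a.e., where $u$ is the entropy solution with datum $u_0$.*

For $F$ nonincreasing in $\rho$, this is the uniqueness theorem for measure-valued or kinetic solutions [9, 14]. The weaker condition (b) is what the particle system will provide.

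2.3. *The hydrodynamic limit.* Let $\alpha^N(\eta)=N^{-d}\sum_x\eta(x)\delta_{x/N}$. A sequence $\eta^N$ has *profile* $u_0$ if $\alpha^N(\eta^N)\to u_0\,dx$ vaguely. Our main result is the following.

THEOREM 2.1. *Let $d\ge1$ and assume* (A1)–(A4). *Suppose that for each $N$ the variables $\eta^N_0(x)$, $x\in\mathbb Z^d$, are independent, with laws $\theta^N_x$ satisfying*

$$\theta^N_{[N\cdot]}\longrightarrow\theta(\cdot)\quad\text{in }L^1_{\rm loc}(\mathbb R^d;\mathbb R^{K+1}).\tag{4}$$

*Let $u_0(x)$ be the mean of $\theta(x)$. Then almost surely $\alpha^N(\eta^N_{Nt})\to u(\cdot,t)\,dx$ vaguely, uniformly on bounded time intervals. Here $u$ is the entropy solution of* (1) *with datum $u_0$ and the Lipschitz flux $G$ defined below.*

In one dimension the structure of the initial state is irrelevant.

THEOREM 2.2. *Let $d=1$ and assume* (A1)–(A4). *If $\eta_0^N$ has profile $u_0$ almost surely, the conclusion of Theorem* 2.1 *holds. If it has profile $u_0$ in probability, the conclusion holds in probability.*

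This contains Theorem 2.2 of [3] and the strong law of [4].

To define $G$, let $\mathcal I$ and $\mathcal S$ be the sets of invariant and of shift-invariant probability measures. Write $\hat\eta(x)$ for the average of $\eta$ over the *block* $x+\{-\ell,\dots,\ell\}^d$. The density $\bar\eta=\lim_{\ell\to\infty}\hat\eta(0)$ exists a.s. under any measure in $\mathcal S$. Let $\mathcal R$ be the set of $\rho$ for which some $\nu_\rho\in\mathcal I\cap\mathcal S$ has $\bar\eta=\rho$ a.s. By Proposition 3.1, $\nu_\rho$ is unique and $\mathcal R$ is closed. As in [3], we set

$$G(\rho)=\nu_\rho(j)\quad(\rho\in\mathcal R),\qquad j(\eta)=\sum_zz\,b_{0,z}(\eta),\tag{5}$$

and take $G$ affine on each gap of $\mathcal R$.

REMARK. We do not decide whether $\mathcal R=[0,K]$. Unbounded occupation numbers and random environments are not treated.

Convergence in (4) cannot be replaced by weak convergence.

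COROLLARY 2.1. *For $d\ge2$ the statement of Theorem* 2.2 *is false, even for simple exclusion and deterministic initial configurations.*

PROOF. Take $K=1$, with jumps $e_1,\pm e_2,\dots,\pm e_d$ at rate one. Bernoulli measures are invariant, so $G(u)=u(1-u)e_1$. The datum $u_0^n=\mathbf 1\{x_1<0,\ [nx_2]\text{ even}\}$ has entropy solution $f(x_1/t)\mathbf 1\{[nx_2]\text{ even}\}$, where $f(s)=0\vee\frac{1-s}2\wedge1$.

Apply Theorem 2.1 to the configurations $u_0^n(\cdot/N)$, and let $n=n(N)$ diverge slowly. We obtain a sequence with profile $\frac12\mathbf 1\{x_1<0\}$ whose profile at time 1 is, in probability, $\frac12f(x_1)$. This is less than $1/2$ for $-1<x_1<0$, where the entropy solution equals $1/2$. □

**3. Coupling and invariant measures.**

3.1. *Discrepancies.* By (A3) and (A4), each map $T$ preserves order. Both brackets in

$$\kappa_T(\eta,\xi)=[T(\eta\vee\xi)-T\eta\vee T\xi]+[T\eta\wedge T\xi-T(\eta\wedge\xi)]$$

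are therefore nonnegative at every site. As for monotone difference schemes [8],

$$|T\eta-T\xi|=T(\eta\vee\xi)-T(\eta\wedge\xi)-\kappa_T(\eta,\xi),\qquad(T\eta-T\xi)^+\le T(\eta\vee\xi)-T\xi.\tag{6}$$

For two systems put $D=|\eta-\xi|$ and $J_{x,z}=b_{x,z}(\eta\vee\xi)-b_{x,z}(\eta\wedge\xi)$, so that

$$|J_{x,z}|\le\bar b(z)[D(x)+D(x+z)].\tag{7}$$

The *loss rate* $k(\eta,\xi)$ is the integral of $\kappa_T(\eta,\xi)$ against the intensity of marks per unit time. For a summable weight $\varphi$, (6) gives

$$\frac d{dt}\mathbb E\sum_x\varphi D=\mathbb E\Big[\sum_xD\,\partial_t\varphi+\sum_{x,z}\big(\varphi(x+z)-\varphi(x)\big)J_{x,z}-\sum_x\varphi k\Big].\tag{8}$$

We need a weight adapted to long jumps. Put $\beta(z)=\bar b(z)+\bar b(-z)$ and $\pi_N(z)=N\beta(z)\mathbf 1\{|z|>N\}$. By (A2) the mass of $\pi_N$ tends to zero, and we take $N$ so large that it is at most $1/2$. Define

$$\chi_0=\sum_{i\ge0}\pi_N^{*i}*e^{-|\cdot|/N},\qquad\chi(x,t)=e^{-\lambda t/N}\chi_0(x),\qquad\lambda=3+2\sum_z|z|\beta(z).$$

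Then $e^{-|x|/N}\le\chi_0(x)\le2$ and $\sum_x(\chi_0(x)-e^{-|x|/N})=o(N^d)$. Also $\chi_0(x+z)\le e^{|z|/N}\chi_0(x)$ and $\pi_N*\chi_0\le\chi_0$. Using these two bounds for $|z|\le N$ and $|z|>N$ respectively, we get

$$\partial_t\chi(x)+\sum_z\beta(z)|\chi(x+z)-\chi(x)|\le-\chi(x)/N.\tag{9}$$

By (7)–(9), for $s\le t$,

$$\mathbb E\sum_x\chi(x,t)D_t(x)+\int_s^t\mathbb E\sum_x\chi k\,dt'\le\mathbb E\sum_x\chi(x,s)D_s(x).\tag{10}$$

Comparison with the system restarted from $\eta_s\vee\xi_s$ shows that $\mathbb E\sum_x\chi(\eta_t-\xi_t)^+$ is nonincreasing as well.

For almost sure statements we use the following consequence of Bernstein's inequality for martingales [18] and the Borel–Cantelli lemma.

(M) *If martingales $M^N$ start at zero, and their jumps and predictable quadratic variations are bounded by $C/N$, then $\sup|M^N|\to0$ a.s.*

LEMMA 3.1. *For two sequences of systems, consider the pair*

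$$\big((\eta(0)-\xi(0))^+,\ j(\eta\vee\xi)-j(\xi)\big)\quad\text{evaluated at }\tau_{[Nx]}(\eta_{Nt},\xi_{Nt}).\tag{11}$$

*It satisfies* (3), *with its own initial value as datum, up to an error vanishing a.s. and in mean as $N\to\infty$. If $\xi\equiv0$, equality holds up to such an error.*

*Moreover, for $\phi\in C_c^\infty(\mathbb R^d)$, the map $t\mapsto\alpha^N(\eta_{Nt})(\phi)$ is the sum of a $C$-Lipschitz function and a martingale that a.s. tends to zero locally uniformly.*

PROOF. By (6), a mark increases $N^{-d}\sum_x\phi(x/N,t/N)(\eta-\xi)^+(x)$ by at most

$$N^{-d}\big[\phi(\tfrac{x+z}N,\tfrac tN)-\phi(\tfrac xN,\tfrac tN)\big]\big(\mathbf 1\{a<b_{x,z}(\eta\vee\xi)\}-\mathbf 1\{a<b_{x,z}(\xi)\}\big),$$

with equality if $\xi\equiv0$. The absolute value of the square bracket has sum over $x$ at most $C|z|N^{d-1}$. Hence (M) applies to the compensated sum of these increments. Taylor expansion of the compensator, with dominated convergence in $z$, gives the assertions. □

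3.2. *Invariant measures.* The next statement extends Proposition 3.1 of [3]. Its proof follows Liggett's coupling method [11], adapted to (A1).

PROPOSITION 3.1. *The set $\mathcal R$ is closed and contains $0$ and $K$. The measures $\nu_\rho$ are unique and stochastically increasing in $\rho$, and every element of $\mathcal I\cap\mathcal S$ is a mixture of them. The flux $G$ is Lipschitz, and*

$$\varepsilon_\ell:=\sup_{\rho\in\mathcal R}\nu_\rho|\hat\eta(0)-\rho|\longrightarrow0\qquad(\ell\to\infty).$$

Call a law on $\mathbf X^2$ a *stationary coupling* if it is invariant under $\tilde L$ and under shifts.

LEMMA 3.2. *Under a stationary coupling, a.s. $\eta\le\xi$ or $\xi\le\eta$.*

PROOF. By (8), the loss rate vanishes on the support. By stationarity, the support is preserved by every transition of positive rate.

Consider a self-avoiding path whose steps lie in the set in (A1). Along it, marks with $a<b(z,1,K-1)$ move a particle whenever this is possible. Finitely many such marks pack the particles of both configurations at the end of the path, after which the configurations are ordered on it. The sums of $\eta-\xi$ and of $|\eta-\xi|$ over the path have not changed. So the configurations were already ordered on the path.

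Let $M$ be the semigroup generated by these steps and $0$. By loop erasure, $\eta-\xi$ cannot have opposite signs at $y$ and at a point of $y+M$. Given $x,y$, use (A1) to write $x+s=y+s'$ with $s,s'\in M$. If $\eta(x)>\xi(x)$, Poincaré recurrence a.s. gives the same inequality at $x+is$ for some $i\ge1$. This point belongs to $y+M$, so $\eta(y)\ge\xi(y)$. □

PROOF OF PROPOSITION 3.1. Clearly $0,K\in\mathcal R$. By (A2), $\mathbb E|\hat\eta_t(0)-\hat\eta_0(0)|\le Ct/\ell$, so $\bar\eta$ is conserved. The conditional laws of an element of $\mathcal I\cap\mathcal S$ given $\bar\eta$ thus belong to $\mathcal I\cap\mathcal S$. This gives the mixture representation.

Any two elements of $\mathcal I\cap\mathcal S$ have a stationary coupling, obtained as a Cesàro limit. If their densities are constants $\rho\le\rho'$, Lemma 3.2 and the ergodic theorem give $\mathbb E(\eta(0)-\xi(0))^+=(\rho-\rho')^+=0$. This proves monotonicity and uniqueness.

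The same coupling shows that $G$ is Lipschitz, by (7), and that $\rho\mapsto\nu_\rho|\hat\eta(0)-\rho|$ is 2-Lipschitz. If $\rho_i\to\rho$, a limit point $\nu\in\mathcal I\cap\mathcal S$ of $\nu_{\rho_i}$ therefore satisfies

$$\nu|\hat\eta(0)-\rho|\le\nu_{\rho_i}|\hat\eta(0)-\rho_i|+2|\rho-\rho_i|$$

for all $i,\ell$. Hence $\rho\in\mathcal R$. Finally, $\varepsilon_\ell\to0$ by equicontinuity on the compact set $\mathcal R$. □

Under a stationary coupling $\mu$, the laws of $\eta\vee\xi$ and $\eta\wedge\xi$ belong to $\mathcal I\cap\mathcal S$, by Lemma 3.2. Consequently

$$\begin{gathered}\mu|\hat\eta(x)-\bar\eta|\le\varepsilon_\ell,\qquad\mu[(\eta(0)-\xi(0))^+]=\mu[(\bar\eta-\bar\xi)^+],\\ \mu[j(\eta)]=\mu[G(\bar\eta)],\qquad\mu[j(\eta\vee\xi)]=\mu[G(\bar\eta\vee\bar\xi)],\end{gathered}\tag{12}$$

and likewise with $\wedge$ in place of $\vee$.

3.3. *Space-time averages.* For random variables $X(x,t)$ indexed by microscopic space and time, put

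$$\langle X\rangle=\frac1Z\int_0^\infty\sum_x\chi(x,t)\,\mathbb EX(x,t)\,dt,\qquad Z=\frac N\lambda\sum_x\chi_0(x).$$

From now on $o(1)$ denotes a quantity that vanishes when $N\to\infty$ and then $\ell\to\infty$. We write $X\approx X'$ for $\langle|X-X'|\rangle=o(1)$.

Let $\mu_N$ be the law of $\tau_x(\eta_t,\xi_t)$, averaged with a weight proportional to $\chi$ or to $\phi(x/N,t/N)$, where $\phi\ge0$ is a test function. For local $g$, Dynkin's formula gives $\mu_N(\tilde Lg)=O(1/N)$, and summation by parts gives $\mu_N(g\circ\tau_y-g)=O(1/N)$. All limit points are thus stationary couplings.

It follows that two systems are ordered on a block with averaged probability tending to one. It also follows that the equalities in (12) hold under $\mu_N$ up to $o(1)$, with block averages in place of densities. We refer to these facts as the *one-block estimate*.

**4. The influence of a half-space.** Let $U_x$, $x\in\mathbb Z^d$, be independent uniform variables, independent of the marks. We regard $U_x$ as located at $(x,0)$, and call the marks and the $U_x$ the *inputs*. Let $Y$ be an auxiliary variable independent of the inputs.

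Consider systems $\eta$ and $\gamma\le\gamma'$, possibly depending on $N$, whose initial values at $x$ are functions of $(U_x,Y)$. We call

$$\zeta=(\eta\vee\gamma)\wedge\gamma'$$

a *truncated system*. Since $T(\eta\wedge\gamma')\vee T\gamma\le T\zeta\le T(\eta\vee\gamma)\wedge T\gamma'$, its value after a mark differs from $T\zeta$, site by site, by at most $\kappa_T(\eta,\gamma)+\kappa_T(\eta,\gamma')$. We call this difference the *defect*, and measure it by

$$\Gamma(t_0)=\limsup_{N\to\infty}N\big\langle\mathbf 1\{t\ge t_0\}[k(\eta,\gamma)+k(\eta,\gamma')]\big\rangle,\qquad\Gamma=\inf_{t_0\ge0}\Gamma(t_0).$$

By (10), $\Gamma(0)\le2K\lambda$. The system $\eta$ itself is a truncated system with $\Gamma=0$: take $\gamma\equiv0$ and $\gamma'\equiv K$.

Fix $n\in\{\pm e_1,\dots,\pm e_d\}$ and $w\in\mathbb R$, and put $p=p(x,t)=n\cdot x-wt$. Let $\mathcal B_r$ be the $\sigma$-field generated by $Y$ and the inputs located in $\{p<r\}$. Define

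$$A_c(s)=\big\langle\operatorname{Var}\big(\mathbf 1\{\hat\zeta_t(x)>c\}\mid\mathcal B_{p(x,t)+s}\big)\big\rangle,\qquad A(s)=\int_0^KA_c(s)\,dc.$$

Both are nonincreasing in $s$. Construct $\zeta^r$ in the same way as $\zeta$, after replacing the inputs in $\{p\ge r\}$ by independent copies. Given $\mathcal B_r$, the processes $\zeta$ and $\zeta^r$ are independent and identically distributed. Hence

$$\begin{gathered}2A_c(s)=\langle|\mathbf 1\{\hat\zeta>c\}-\mathbf 1\{\hat\zeta^{p+s}>c\}|\rangle,\\ 2A(s)=\langle|\hat\zeta-\hat\zeta^{p+s}|\rangle\ge\langle|\hat\zeta-\mathbb E[\hat\zeta\mid\mathcal B_{p+s}]|\rangle.\end{gathered}\tag{13}$$

PROPOSITION 4.1. *For every $\delta>0$,*

$$\int_0^K(n\cdot G'(c)-w)\,[A_c(0)-A_c(\delta N)]\,dc+\delta A(\delta N)\le\delta\Gamma+o(1).$$

The proof compares the currents of discrepancies through two parallel hyperplanes. The idea resembles the treatment of outflow boundaries for open systems [2]: discrepancies created in the resampled region cannot advance against the characteristics.

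PROOF. Fix $t_0$ and an integer $R$, and put $S=\delta N$. A term is *negligible* if it vanishes when $N\to\infty$ and then $R\to\infty$. Let $\psi$ vanish outside $[R,S+R]$, equal one on $[2R,S]$, and interpolate linearly in between. Let $D^r$ and $J^r_{x,z}$ refer to the pair $(\zeta,\zeta^r)$, and put $J^r(x)=\sum_zzJ^r_{x,z}$.

*Step* 1. We claim that, up to negligible terms,

$$\int\psi'(s)\langle n\cdot J^{p+s}-wD^{p+s}\rangle\,ds+\frac1N\int\psi(s)\langle D^{p+s}\rangle\,ds\le2\delta\Gamma(t_0).\tag{14}$$

Write $\psi_x=\psi(r-p(x,t))$. Compute the derivative of $\mathbb E\sum_x\chi\psi_xD^r$ as in (8), and discard the loss term. Then integrate over $t\ge t_0$ and $r\in\mathbb R$, and divide by $Z$. The sum of the following five contributions is nonnegative.

(i) *The value at time $t_0$.* The quantity $\mathbb ED^{p+s}_{t_0}(x)$ is at most $K$ times the probability that the backward cluster of $(x,t_0)$ reaches the resampled region. This probability tends to zero as $s\to\infty$, uniformly in $x$ and $N$. Its integral against $\psi$ is $o(N)$, so the contribution is negligible.

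(ii) *Defects.* Those of $\zeta^r$ have the same law as those of $\zeta$, and $\int\psi\le\delta N$. They contribute at most $2\delta\Gamma(t_0)$ in the limit.

(iii) *Unshared marks.* A mark located in $\{p\ge r\}$ has $\psi_x=0$. For a given jump $z$, we have $\psi_{x+z}>0$ only if $|z|\ge R$ and $r$ lies in an interval of length at most $|z|$. Treating these marks as shared thus makes an error of at most $C\sum_{|z|\ge R}|z|\bar b(z)$.

For the two remaining contributions, write the increment of the weight as

$$\psi_{x+z}[\chi(x+z)-\chi(x)]+\chi(x)[\psi_{x+z}-\psi_x].$$

(iv) *Variation of $\chi$.* Apply (7), and replace $\psi_{x+z}D^r(x)$ by $\psi_xD^r(x)$. Since $\int|\psi_{x+z}-\psi_x|\,dr\le2|z|$, the error is at most

$$C\sum_z|z|\bar b(z)\,\frac1Z\int\sum_x|\chi(x+z,t)-\chi(x,t)|\,dt.$$

It vanishes by dominated convergence. By (9), what remains, together with the term in $\partial_t\chi$, is at most $-N^{-1}\int\psi(s)\langle\mathbf 1\{t\ge t_0\}D^{p+s}\rangle ds$.

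(v) *Variation of $\psi$.* With $s=r-p(x,t)$ we have $\partial_t\psi_x=w\psi'(s)$, and

$$\int|\psi(s-n\cdot z)-\psi(s)+(n\cdot z)\psi'(s)|\,ds\le C|z|\min(1,|z|/R).$$

Up to a negligible error, this contribution is minus the first term of (14), restricted to $t\ge t_0$.

Restoring the times $t<t_0$ in (iv) and (v) costs $O(1/N)$. This proves (14).

*Step* 2. Let $s_0$ be $R$ or $S$. Average the law of $\tau_x(\zeta_t,\zeta^r_t)$ over $(x,t,r)$ with the weight

$$(RZ)^{-1}\chi(x,t)\,\mathbf 1\{s_0\le r-p(x,t)\le s_0+R\}.$$

The total variation of this weight in $t$, or under a fixed shift of $x$, is $O(1/R+1/N)$. In Dynkin's formula for a local function, defects contribute $O(1/N)$. For large $R$, unshared marks contribute $O(\sum_{|z|\ge R/2}\bar b(z))$.

As in Section 3.3, all limit points as $N\to\infty$ and then $R\to\infty$ are therefore stationary couplings. By (12) and (13), up to negligible terms and $O(\varepsilon_\ell)$,

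$$\frac1R\int_{s_0}^{s_0+R}\langle n\cdot J^{p+s}-wD^{p+s}\rangle\,ds=\frac2R\int_{s_0}^{s_0+R}\!\int_0^K(n\cdot G'(c)-w)A_c(s)\,dc\,ds.\tag{15}$$

*Step* 3. In the expression (13) for $A(s+2R)$, replace $x$ by $x-2Rn$. The resampled half-space is then the one appearing in $A(s)$. Since $\zeta^r$ has the law of $\zeta$,

$$A(s)-A(s+2R)\le\langle|\hat\zeta_t(x)-\hat\zeta_t(x-2Rn)|\rangle+CR/N.$$

The $\chi$-averaged law of $\zeta$ has its limit points in $\mathcal I\cap\mathcal S$, because defects again contribute $O(1/N)$. By (12), the right side has upper limit at most $2\varepsilon_\ell$ as $N\to\infty$. Since each $A_c$ is monotone, we may replace $A_c(s)$ in (15) by $A_c(0)$ when $s_0=R$, and by $A_c(S)$ when $s_0=S$.

In the second term of (14), replacing $D^r$ by its block average costs $O(\ell/N)$. That average is at least $|\hat\zeta-\hat\zeta^r|$. Up to a negligible error, this term is therefore at least $2\delta A(S)$.

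Insert these estimates in (14), let $\ell\to\infty$, and take the infimum over $t_0$. □

COROLLARY 4.1. *Let $I\subset[0,K]$ be a closed interval with $\operatorname{dist}(\hat\zeta,I)\approx0$, and let $v\in\mathbb R^d$ satisfy $n\cdot v>w$. Then*

(i) $(n\cdot v-w)[A(0)-A(\delta N)]\le\int_I|G'-v|+\delta\Gamma+o(1)$;

(ii) *if $\Gamma=0$, then* $(n\cdot v-w)A(0)\le\int_I|G'-v|+o(1)$.

PROOF. We have $0\le A_c\le1$ and $\int_{I^c}A_c(0)\,dc\le\langle\operatorname{dist}(\hat\zeta,I)\rangle$. This gives (i). For (ii), take $\delta>V+|w|$ in Proposition 4.1, so that the terms evaluated at $\delta N$ have nonnegative sum. □

**5. Systems of constant density.** Let $\mathcal E$ consist of $0$, $K$ and the points having no neighborhood on which $G$ is affine. It is a closed subset of $\mathcal R$. Let $I(\rho)=[\rho_-,\rho_+]$ be $\{\rho\}$ if $\rho\in\mathcal E$, and otherwise the closure of the component of $[0,K]\setminus\mathcal E$ containing $\rho$. The flux is affine on $I(\rho)$.

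For $\mathcal C=\mathcal R$ or $\mathcal E$, call $c$ *regular for $\mathcal C$* in either of the following cases, and attach to it intervals $I_i$ with endpoints in $\mathcal C$.

- If $c\notin\mathcal C$, every $I_i$ is the closure of the gap of $\mathcal C$ containing $c$.
- If $c\in\mathcal C$ is a Lebesgue point of $G'$ and the limit of a strictly decreasing sequence $c_i\in\mathcal C$, then $I_i=[c,c_i]$.

Almost every $c$ is regular, and then

$$|I_i|^{-1}\int_{I_i}|G'-G'(c)|\longrightarrow0,\tag{16}$$

the integral being zero in the first case.

For $c\in\mathcal R$, let $\omega^c$ be a system with initial law $\nu_c$, whose initial configuration is independent of the inputs.

5.1. *Relaxation from a product measure.*

PROPOSITION 5.1. *Let the $\xi_0(x)$ be i.i.d. with mean $\rho$, each a function of $U_x$. Then*

$$\lim_{t\to\infty}\mathbb E\big[(\xi_t(0)-\omega_t^{\rho_+}(0))^++(\omega_t^{\rho_-}(0)-\xi_t(0))^+\big]=0.$$

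*In particular, if $\rho\in\mathcal E$, the law of $\xi_t$ converges to $\nu_\rho$.*

PROOF. For $c\in\mathcal R$, put $m_t(c)=\mathbb E(\xi_t(0)-\omega^c_t(0))^+$. By (8) and shift invariance, $-2\partial_tm_t(c)$ is the mean loss rate per site. So $m_t(c)$ decreases to a limit $m(c)$, and the loss rate is integrable in time. Consequently $\Gamma=0$ for any truncation of $\xi$ by $\omega^{c_1}\le\omega^{c_2}$, where $Y$ is an ordered coupling of their initial configurations.

Let $\int\nu_r\,\pi(dr)$ be a limit point of the averaged laws of $\xi$. Then $\pi$ has mean $\rho$, and $m(c)=\int(r-c)^+\pi(dr)$ by (12). It suffices to show that $G$ is affine on the convex hull $H$ of the support of $\pi$. Indeed this gives $H\subset I(\rho)$, hence $m(\rho_+)=0$ and $m(\rho_-)=\rho-\rho_-$.

Suppose that $G$ is not affine on $H$. There are then points $c<c'$ in the interior of $H$, regular for $\mathcal R$, with $G'(c)\ne G'(c')$. Choose $n,w$ so that

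$$n\cdot G'(c)>w>n\cdot G'(c').$$

Take attached intervals $I=[c_1,c_2]$ and $I'$ with disjoint interiors, for which the averages in (16) are at most $\varepsilon$. Put

$$X=\frac1{|I|}\int_I\mathbf 1\{\hat\xi>r\}\,dr,\qquad X'=\frac1{|I'|}\int_{I'}\mathbf 1\{\hat\xi>r\}\,dr.$$

Since $I$ lies below $I'$, we have $(1-X)X'=0$.

Let $\zeta=(\xi\vee\omega^{c_1})\wedge\omega^{c_2}$. The one-block estimate gives $\hat\zeta\approx c_1+|I|X$. Since $\mathbb E\hat\zeta=c_1+m_t(c_1)-m_t(c_2)$, it follows that

$$\mathbb EX\approx x_I:=\frac1{|I|}\int_I\pi((r,K])\,dr.$$

By Corollary 4.1(ii) and (13),

$$\langle|X-\mathbb E[X\mid\mathcal B_p]|\rangle\le C\varepsilon+o(1),$$

with $C$ independent of $\varepsilon$. As $X$ does not involve $Y$, this conditional expectation depends only on the inputs in $\{p<p(x,t)\}$.

The same argument with $(-n,-w)$ approximates $X'$ by its conditional expectation given the inputs in $\{p>p(x,t)\}$. The two approximations are independent. Hence

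$$0=\langle(1-X)X'\rangle\ge(1-x_I)x_{I'}-C\varepsilon-o(1).$$

Letting $\varepsilon\to0$ along the attached intervals gives $\pi([0,c])\,\pi((c',K])=0$. This is impossible for interior points of $H$. □

5.2. *Reference systems.* From here through Section 6.2 we assume the hypotheses of Theorem 2.1.

For a law $\theta$ on $\{0,\dots,K\}$ with mean $m$, let $\theta^\rho$ be the law with mean $\rho$ obtained by mixing $\theta$ with $\delta_0$ if $\rho\le m$, and with $\delta_K$ if $\rho\ge m$. It is stochastically increasing in $\rho$ and continuous in $\theta$.

Realize $\eta_0(x)$ and $\xi_0^\rho(x)$ as the quantiles at $U_x$ of $\theta^N_x$ and $(\theta_x^N)^\rho$. The systems $\xi^\rho$ increase with $\rho$, from $\xi^0\equiv0$ to $\xi^K\equiv K$, and

$$\mathbb E(\eta_0(x)-\xi_0^\rho(x))^+=(\mathbb E\eta_0(x)-\rho)^+.\tag{17}$$

LEMMA 5.1. *For every $\rho$, $\operatorname{dist}(\hat\xi^\rho,I(\rho))\approx0$ and $\langle|\mathbb E\xi^\rho-\rho|\rangle\to0$.*

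PROOF. Fix $t_0$. By (4), $\theta^N_{[Ny]+z}\to\theta(y)$ locally in measure for each $z$. By the Feller property, $\mathbb E(\xi^\rho_{t_0}-\omega^{\rho_+}_{t_0})^+([Ny])$ then converges locally in measure to the corresponding quantity for the i.i.d. law $\theta(y)^\rho$. By Proposition 5.1 and dominated convergence,

$$\lim_{t_0\to\infty}\limsup_{N\to\infty}N^{-d}\,\mathbb E\sum_x\chi(x,t_0)(\xi^\rho_{t_0}-\omega^{\rho_+}_{t_0})^+(x)=0.$$

The expected sum is nonincreasing in time, so $\langle(\xi^\rho-\omega^{\rho_+})^+\rangle\to0$. The same argument applies to $(\omega^{\rho_-}-\xi^\rho)^+$. This proves the first assertion.

Since $G$ is affine on $I(\rho)$, Lemma 3.1 and the one-block estimate show that every weak limit of $\mathbb E\xi^\rho_{Nt}([Nx])$ solves a transport equation with constant velocity and datum $\rho$. The limit is thus $\rho$. By the Lipschitz bound in Lemma 3.1, weak convergence holds at each time.

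Now apply (10) to $\xi^\rho$ and the system started from the translated marginals $(\theta^N_{x+y})^\rho$, realized with the same $U_x$. By (4), for fixed $t$ the functions $\mathbb E\xi^\rho_{Nt}([N\cdot])$ are asymptotically equicontinuous under translations in $L^1_{\rm loc}$. Their convergence is therefore strong. □

The next proposition controls whatever phase separation occurs in the reference systems.

PROPOSITION 5.2. *Let $\rho\notin\mathcal E$ and $v\ne G'(\rho)$. Let $\zeta$ be a truncated system without auxiliary variable, and $I$ a closed interval with $\operatorname{dist}(\hat\zeta,I)\approx0$. Then*

$$\langle|\operatorname{Cov}(\hat\zeta,\hat\xi^\rho)|\rangle\le K\left(\frac{|I|\int_I|G'-v|}{|v-G'(\rho)|_\infty}\right)^{1/2}+o(1).$$

PROOF. Choose $n$ with $n\cdot(v-G'(\rho))=|v-G'(\rho)|_\infty$. For small $\delta>0$, put $w=n\cdot G'(\rho)+\delta^2$.

Apply Corollary 4.1(ii) to $\xi^\rho$, with the interval $I(\rho)$ and the velocity $G'(\rho)$, once for $(-n,-w)$ and once for $(n,w-2\delta^2)$. Each application approximates $\hat\xi^\rho$ by its conditional expectation given the inputs in a half-space. Inputs in disjoint regions are independent, so composing the two conditional expectations amounts to conditioning on the intersection. Thus $\hat\xi^\rho\approx\mathbb E[\hat\xi^\rho\mid\mathcal G]$, where $\mathcal G=\mathcal G(x,t)$ is generated by the inputs at points $(x',t')$ with

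$$0<p(x',t')-p(x,t)<2\delta^2(t-t').$$

If $t\le N/(2\delta)$, then $\mathcal G$ is contained in $\mathcal B_{p+\delta N}$ and independent of $\mathcal B_p$. Put $f_c=\mathbf 1\{\hat\zeta>c\}$. The variable $\mathbb E[f_c\mid\mathcal G]-\mathbb Ef_c$ is then the projection on $\mathcal G$ of $\mathbb E[f_c\mid\mathcal B_{p+\delta N}]-\mathbb E[f_c\mid\mathcal B_p]$. With $A_c$ referring to $\zeta$, this gives

$$\big\langle\mathbf 1\{t\le N/(2\delta)\}\operatorname{Var}\mathbb E[f_c\mid\mathcal G]\big\rangle\le A_c(0)-A_c(\delta N).$$

Later times have total weight $e^{-\lambda/(2\delta)}$. Since $\hat\zeta\approx\min I+\int_If_c\,dc$, the Cauchy–Schwarz inequality yields

$$\langle|\operatorname{Cov}(\hat\zeta,\hat\xi^\rho)|\rangle\le K\big(|I|[A(0)-A(\delta N)]\big)^{1/2}+Ce^{-\lambda/(2\delta)}+o(1).$$

Apply Corollary 4.1(i) and let $\delta\to0$. □

**6. General hydrodynamics.**

6.1. *Convergence of the mean.*

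PROPOSITION 6.1. *For all $d\ge1$, $t\ge0$ and $\phi\in C_c^\infty(\mathbb R^d)$, we have $\mathbb E\alpha^N(\eta_{Nt})(\phi)\to\int\phi\,u(\cdot,t)\,dx$.*

PROOF. Take the expectation of (11) with $\xi=\xi^\rho$. Any subsequence has a further subsequence along which it converges weak-$*$, for all rational $\rho$, to a limit $(q(\rho),Q(\rho))$. By Lemma 5.1 and (7), the convergence extends to all $\rho$, and for $\sigma<\sigma'$,

$$0\le q(\sigma)-q(\sigma')\le\sigma'-\sigma,\qquad|Q(\sigma)-Q(\sigma')|\le C(\sigma'-\sigma).$$

Choose versions that are Lipschitz in $\rho$, and put $F=-\partial_\rho q\in[0,1]$. We have $q(K)=0$ and $Q(K)=0$. Lemma 3.1 and (17) give condition (a) of Proposition 2.1. It remains to identify $Q$ and prove (b).

*Step* 1: *the flux.* Let $\sigma$ be regular for $\mathcal E$. Let $\sigma'\downarrow\sigma$ along a sequence, taken within the same gap if $\sigma\notin\mathcal E$, and within $\mathcal E$ otherwise. Let $I$ be the attached interval, that is, $I(\sigma)$ or $[\sigma,\sigma']$ respectively. Set

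$$\zeta=(\eta\vee\xi^\sigma)\wedge\xi^{\sigma'},\qquad W_\sigma=\hat\zeta-\hat\xi^\sigma,\qquad H_\sigma=\hat\xi^{\sigma'}-\hat\xi^\sigma.$$

Then $0\le W_\sigma\le H_\sigma$. Since $\zeta-\xi^\sigma=(\eta-\xi^\sigma)^+-(\eta-\xi^{\sigma'})^+$, the rescaled field $\mathbb EW_\sigma$ converges weakly to $q(\sigma)-q(\sigma')$. By the one-block estimate, $\mathbb E[G(\hat\zeta)-G(\hat\xi^\sigma)]$ converges weakly to $Q(\sigma)-Q(\sigma')$ as $N\to\infty$ and then $\ell\to\infty$. By Lemma 5.1, both block averages asymptotically lie in $I$. Hence, a.e.,

$$\big|Q(\sigma)-Q(\sigma')-G'(\sigma)[q(\sigma)-q(\sigma')]\big|\le\int_I|G'-G'(\sigma)|.$$

By (16), the right side is $o(\sigma'-\sigma)$. Fubini's theorem gives $-\partial_\rho Q=G'F$ a.e., as required.

*Step* 2: *condition* (b). Let $\sigma<\rho$ be regular for $\mathcal E$, with $G'(\sigma)\ne G'(\rho)$. Take $\sigma'\le\rho$, and define $\rho'$, $W_\rho$ and $H_\rho$ as in Step 1.

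If $\eta\ge\xi^{\sigma'}$ on the block, then $W_\sigma=H_\sigma$. If $\eta\le\xi^{\sigma'}$ on the block, then $W_\rho=0$. Thus, with averaged probability tending to one,

$$W_\sigma H_\rho\ge W_\rho H_\sigma.\tag{18}$$

Consider the upper limit of $\langle|\operatorname{Cov}(W_\sigma,H_\rho)|\rangle$ as $N\to\infty$ and then $\ell\to\infty$. If $\rho\in\mathcal E$, it is zero, because $H_\rho\approx\rho'-\rho$.

If $\rho\notin\mathcal E$, expand the covariance into four terms and apply Proposition 5.2 to each, with $v=G'(\sigma)$. By (16), the upper limit is zero when $\sigma\notin\mathcal E$, and is $o(\sigma'-\sigma)$ when $\sigma\in\mathcal E$. The same statements hold with $\sigma$ and $\rho$ exchanged.

By Lemma 5.1, $\mathbb EH_\sigma\to\sigma'-\sigma$ and $\mathbb EH_\rho\to\rho'-\rho$ strongly. Taking expectations in (18), we obtain for each test function $\phi\ge0$

$$(\rho'-\rho)\iint\phi\,[q(\sigma)-q(\sigma')]\ge(\sigma'-\sigma)\iint\phi\,[q(\rho)-q(\rho')]-\mathrm{err}.$$

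The error is zero unless exactly one of $\sigma,\rho$ belongs to $\mathcal E$. It is $o(\sigma'-\sigma)$ if that point is $\sigma$, and $o(\rho'-\rho)$ if it is $\rho$.

Divide by $(\sigma'-\sigma)(\rho'-\rho)$ and let both increments tend to zero, beginning with the one at a point of $\mathcal E$ if there is such a point. This gives $\iint\phi\,[F(\sigma)-F(\rho)]\ge0$ for a.e. pair under consideration, which is (b).

Proposition 2.1 now gives $q(0)=u$ for every subsequential limit. Convergence at each fixed time follows from Lemma 3.1. □

6.2. *Proof of Theorem* 2.1 *for $d\ge2$.* Fix $t$ and $\phi\in C_c^\infty(\mathbb R^d)$. For $s\le Nt$, let $\Phi_s(\eta)$ be the expectation of $\alpha^N(\eta_{Nt})(\phi)$ given $\eta_s=\eta$. By (10),

$$|\Phi_s(\eta)-\Phi_s(\eta')|\le CN^{-d}\sum_x\chi_0(x)|\eta(x)-\eta'(x)|.$$

The martingale $\Phi_s(\eta_s)$ thus has jumps at most $CN^{-d}$. Its predictable quadratic variation is at most

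$$CN^{1-2d}\sum_x\chi_0(x)^2\le CN^{1-d}\le C/N,$$

so (M) applies. By the bounded differences inequality for the independent initial values,

$$\mathbb P\big(|\Phi_0(\eta_0)-\mathbb E\Phi_0(\eta_0)|>\varepsilon\big)\le2e^{-\varepsilon^2N^d/C}.$$

Together with Proposition 6.1, this gives a.s. convergence for rational $t$ and a countable dense family of test functions. The last assertion of Lemma 3.1 makes the convergence locally uniform in time. □

6.3. *Dimension one.* We follow the plan of Section 5.2 of [3], approximating the datum by $\{0,K\}$-valued ones.

For a pair of systems, apply (M) to the Dynkin martingales of $N^{-2}\sum_x\phi(x/N,t/N)g(\tau_x(\eta_t,\xi_t))$, for countably many test functions $\phi$ and local functions $g$. This gives a pathwise version of Section 3.3:

(P) *Almost surely, every vague limit point of $\delta_{\tau_{[Nx]}(\eta_{Nt},\xi_{Nt})}\,dx\,dt$ has the form $\mu_{x,t}\,dx\,dt$, where a.e. $\mu_{x,t}$ is a stationary coupling.*

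LEMMA 6.1. *Let $v_0$ be $K$ times the indicator of a locally finite union of intervals, and let $\xi_0^N(x)=v_0(x/N)$. Then the conclusion of Theorem* 2.1 *holds for $\xi^N$, with datum $v_0$.*

PROOF. Apply (P) and Lemma 3.1 to $(\xi,\omega^c)$, for $c$ in a countable dense subset of $\mathcal R$ containing $0$.

By the space-time ergodic theorem, averages of $|\hat\omega^c-c|$ over dilated rectangles converge a.s., to a limit of mean at most $\varepsilon_\ell$. By Fatou's lemma in $\ell$, the second marginals in (P) are a.s. equal to $\nu_c$. The spatial ergodic theorem shows that $(\xi_0^N-\omega_0^c)^+$ a.s. has profile $(v_0-c)^+$.

Fix a realization, and a subsequence along which all these empirical measures converge. Put $F(x,t,\rho)=\mu_{x,t}(\bar\xi>\rho)$, which is nonincreasing in $\rho$. By (12), condition (a) of Proposition 2.1 holds at our values of $c$, and by continuity on all of $\mathcal R$. On each gap of $\mathcal R$, the functions $q(\rho)$, $Q(\rho)$ and $(v_0-\rho)^+$ are affine in $\rho$. So (a) holds for every $\rho$. Proposition 2.1 identifies the limit, and Lemma 3.1 gives uniformity in time. □

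The next lemma is a form of the macroscopic stability of Bramson and Mountford [7], which was extended in [13] to kernels with a finite first moment and nonzero mean. We prove it differently, through the total variation of a function of the height difference.

LEMMA 6.2. *Let $\eta_0^N,\xi_0^N$ be deterministic, with profiles $u_0,v_0$ such that $|\int_0^x(u_0-v_0)|\le\varepsilon$ for all $x$. For $\phi\in C_c^\infty(\mathbb R)$ and $t_1>0$, almost surely*

$$\limsup_{N\to\infty}\sup_{t\le t_1}|\alpha^N(\eta_{Nt})(\phi)-\alpha^N(\xi_{Nt})(\phi)|\le\varpi(\varepsilon),$$

*where $\varpi$ depends only on $\phi$, $t_1$ and the rates, and $\varpi(0+)=0$.*

PROOF. Define $h_t$ by $h_t(x)-h_t(x-1)=\eta_t(x)-\xi_t(x)$ and $h_0(0)=0$, with $h(x)$ changing only when a particle crosses the bond $(x,x+1)$. By (A2) such crossings occur at a finite rate. Let $\Psi(0)=0$ and $\Psi'(s)=\min(|s|,1)$, and put

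$$m_t(x)=|\Psi(h_t(x)/N)-\Psi(h_t(x-1)/N)|,\qquad\mathcal W_t=\sum_x\chi(x,t)m_t(x).$$

Then $m_t\le K/N$, and $\limsup_N\mathcal W_0\le C\varepsilon$.

Consider a mark from $x$ to $y=x+z$. Let $\Lambda$ be the lattice interval with endpoints $x,y$, and let $\Delta$ denote increments at this mark. The height changes only if exactly one system jumps, which requires $D(x)+D(y)\ge1$. It then shifts by one unit on $\Lambda\setminus\{\max\Lambda\}$.

At interior sites of $\Lambda$ we have $|\Delta m|\le K/N^2$. Let $a$ be the value of $\Psi'(h(x)/N)/N$ before the mark. At the two endpoints, both before and after the mark,

$$m=aD+O(|z|/N^2).$$

Since $D(x)+D(y)$ does not increase, it follows that

$$\sum_\Lambda\Delta m\le C|z|/N^2,\qquad|\Delta m(y)|\le m(x)+m(y)+C|z|/N^2.$$

Suppose that $\eta$ and $\xi$ are ordered on $\Lambda$. Then $h$ is monotone on $[\min\Lambda-1,\max\Lambda]$ before and after the mark, with unchanged end values. In this case $\sum_\Lambda\Delta m=0$. Altogether,

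$$\begin{aligned}(\Delta\mathcal W)^+\le{}&|\chi(y)-\chi(x)|\,[m(x)+m(y)]+\frac{C|z|}{N^2}\chi(x)\mathbf 1\{\eta,\xi\text{ not ordered on }\Lambda\}\\&+\frac C{N^2}\Big(|z||\chi(y)-\chi(x)|+\sum_{x'\in\Lambda}|\chi(x')-\chi(x)|\Big).\end{aligned}$$

By (9) and (A2), the compensator of $\sum(\Delta\mathcal W)^+$ is bounded by a constant. Also $|\Delta\mathcal W|\le C/N$, since $\chi\le2$ and $\sum_x\chi\le CN$. By (M), we may a.s. replace this sum by its compensator.

In the compensator, the first term is absorbed by $\sum_xm\,\partial_t\chi$, by (9). For each fixed $z$, the second term vanishes as $N\to\infty$, by (P) and Lemma 3.2. The third vanishes because $\chi$ varies slowly. Both are dominated by $C|z|\bar b(z)$, so we may sum over $z$. Hence a.s.

$$\limsup_{N\to\infty}\sup_{t\le Nt_1}\mathcal W_t\le C\varepsilon.$$

On any bounded macroscopic interval, the oscillation of $\Psi(h_t/N)$ is therefore asymptotically $O(\varepsilon)$. As $\Psi^{-1}$ is uniformly continuous, the oscillation of $h_t/N$ is also small with $\varepsilon$. Summation by parts completes the proof. □

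PROOF OF THEOREM 2.2. For the almost sure statement we condition on the initial configurations. Divide $\mathbb R$ into cells $[i\varepsilon/K,(i+1)\varepsilon/K)$. Let $v_0^\varepsilon$ equal $K$ on an initial segment of each cell and zero on the rest, with the same integral over the cell as $u_0$. Let $v^\varepsilon$ be its entropy solution. By Lemmas 6.1 and 6.2, a.s.

$$\limsup_{N\to\infty}\sup_{t\le t_1}\Big|\alpha^N(\eta_{Nt})(\phi)-\int\phi\,v^\varepsilon(\cdot,t)\Big|\le\varpi(\varepsilon).\tag{19}$$

Choose any sequence of product measures satisfying (4) with mean $u_0$. By Hoeffding's inequality it has profile $u_0$ a.s., so it too satisfies (19). Taking expectations and using Proposition 6.1 gives

$$\sup_{t\le t_1}\Big|\int\phi\,(u-v^\varepsilon)(\cdot,t)\Big|\le\varpi(\varepsilon).$$

Insert this in (19) and let $\varepsilon\to0$. This proves the almost sure statement, and with it Theorem 2.1 for $d=1$. The statement in probability follows by passing to subsequences along which the initial profiles converge a.s. □

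## APPENDIX: PROOF OF PROPOSITION 2.1

*Step* 1. Let $f:[0,K]\to[0,1]$ satisfy $f(\sigma)\ge f(\rho)$ for a.e. pair $\sigma<\rho$ with $G'(\sigma)\ne G'(\rho)$. We claim that

$$\partial_t\int_u^Kf\,dc+\operatorname{div}\int_u^KG'f\,dc\le0\qquad\text{on }\{t>0\}.\tag{20}$$

Since $f=\int_0^1\mathbf 1\{f>s\}\,ds$, we may assume $f=\mathbf 1_B$. Choose $a$ maximal and $a'$ minimal such that $[0,a]\subset B\subset[0,a']$ up to null sets. The entropy inequalities say that the distributions

$$m_c=-\partial_t(c-u)^+-\operatorname{div}[G(c)-G(u\wedge c)]$$

are nonnegative measures. If $a=a'$, this is (20).

Suppose $a<a'$. For $c\in(a,a')$, both $(a,c)\setminus B$ and $(c,a')\cap B$ have positive measure. The hypothesis on $f$ forces $G'$ to take one common value a.e. on these two sets. Varying $c$, we find that $G'$ equals a constant $v$ a.e. on $(a,a')$.

The function $y=(a'-u)^+-(a-u)^+$ therefore satisfies

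$$(\partial_t+v\cdot\nabla)y=m_a-m_{a'}\le m_a.$$

The function $g(s)=|B\cap[a'-s,a']|$ is nondecreasing and 1-Lipschitz. Mollifying $y$ and using $m_a\ge0$, we obtain $(\partial_t+v\cdot\nabla)g(y)\le m_a$. The left side of (20) equals $-m_a+(\partial_t+v\cdot\nabla)g(y)$, which proves the claim.

*Step* 2. We double the variables as in [10]. Write $z=(x,t)$, and consider the pair $(q(z,u(z')),Q(z,u(z')))$. For fixed $z'$, it has nonpositive space-time divergence in $z$, by (a). For a.e. fixed $z$, it has nonpositive divergence in $z'$, by (b) and Step 1.

Test both inequalities against $\phi(z)\varrho_\varepsilon(z-z')$, where $\varrho_\varepsilon$ is a mollifier, and add them. The derivatives of $\varrho_\varepsilon$ cancel. Since $q$ and $Q$ are Lipschitz in $\rho$, we may let $\varepsilon\to0$. With $P(z)=q(z,u(z))\ge0$, this gives

$$\partial_tP+\operatorname{div}[Q(z,u(z))]\le0\quad\text{on }\{t>0\},\qquad|Q(z,u(z))|\le VP.\tag{21}$$

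*Step* 3. For every constant $\rho$ we have $P\le q(\rho)+|u-\rho|$. Thus (a) gives, for nonnegative $\phi\in C_c^\infty(\mathbb R^d)$,

$$\limsup_{s\downarrow0}\frac1s\int_0^s\!\!\int\phi P\,dx\,dt\le2\int\phi\,|u_0-\rho|\,dx.$$

Use a fine partition of unity, choosing $\rho$ separately on each piece so as to approximate $u_0$ in $L^1_{\rm loc}$. This shows that the left side is zero. Integrating (21) over cones shrinking at speed $V$ then gives $P=0$. Hence $F=0$ a.e. on $\{\rho>u\}$.

Finally, $u-q(0)=\int_0^u(1-F)\,dc$ is nonnegative. Together with the flux $G(u)-Q(0)=\int_0^uG'(1-F)\,dc$, it is a solution with datum zero. This flux is bounded by $V(u-q(0))$, so the same cone argument gives $u=q(0)$. Hence $F=1$ a.e. on $\{\rho<u\}$. □
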